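\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.8em}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\mathbf Q}}\newcommand{\Gm}{\mathbf G_m}
\newcommand{\A}{\mathcal A}\newcommand{\G}{\mathcal G}\newcommand{\E}{\mathcal E}\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}\newcommand{\N}{\mathcal N}
\newcommand{\fX}{\mathfrak X}\newcommand{\fN}{\mathfrak N}\newcommand{\fY}{\mathfrak Y}
\newcommand{\kk}{\mathsf k}\newcommand{\hh}{\widehat h}\newcommand{\hI}{\widehat I}
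\newcommand{\one}{\mathbf 1_\infty}\newcommand{\eps}{\varepsilon}\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\hgt}{ht}

\title[Small points near subgroups in semiabelian schemes]{Subgroups, Betti rank, and small points in semiabelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a subvariety of a semiabelian scheme that lies in no proper
relative special subvariety. Consider the points of $X$ that differ by a
toric point of small height from an affine algebraic subgroup of their
fibre, of codimension greater than $\dim X$. We prove that they are not
Zariski dense. The relative Manin--Mumford theorem of Nguyen-Dang is the
case of finite subgroups and height zero. The abelian quotient is
arbitrary, and no height bound or nondegeneracy is assumed. One may
replace $\dim X$ by half the mixed Betti rank, which is the exact
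threshold, and affine subgroups by the subgroups above any fixed abelian
subscheme. For toric extensions of elliptic schemes we allow all subgroups
and all small points. This proves the common generalization of Pink's
conjecture and the relative Bogomolov conjecture for those families. The
proof combines separated height scales, the product theorem, mixed
Ax--Schanuel, and an $L^2$ estimate coming from central monodromy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Manin--Mumford theorem has two classical strengthenings. The Bogomolov
problem replaces torsion points by points of small height, and the
Zilber--Pink problem \cite{Pink} replaces them by algebraic subgroups of
large codimension. One combines the two by asking that a subvariety stay at
a positive distance, measured by the height, from all such subgroups. For
results of this kind in a fixed group, see \cite{Poonen,Viada,Habegger}.

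In families, Gao--Habegger proved the relative Manin--Mumford theorem for
abelian schemes \cite{GH}. For semiabelian schemes one must exclude the
Ribet loci \cite{BE,GuHuang}, and the corrected statement was proved by
Nguyen-Dang \cite[Theorem~1.1]{ND}. We strengthen that theorem in both
classical directions at once.

\subsection{Subgroups and toric small points}
Let $S$ be a smooth irreducible quasi-projective variety, and let
\[
 0\longrightarrow\Gm^r\longrightarrow\G\xrightarrow{\ p\ }\A\longrightarrow0
\]
be a semiabelian scheme over $S$ of relative dimension $d=g+r$. Any torus
splits over a finite \'etale cover, so this form loses nothing. Let
$X\subseteq\G$ be closed, irreducible, and dominant over $S$. It is
\emph{relatively nonspecial} if no proper relative special subvariety
contains it \cite[Definition~2.1]{ND}. In local period coordinates
$(\tau,\mathsf z,\mathsf w,\mathsf t)$ write $\mathsf z=a_1+\tau a_2$ with
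$a_1,a_2$ real. Let $\ell(X)$ be half the maximal real rank on $X$ of the
mixed Betti map $(a_1,a_2,\mathsf t-\mathsf wa_2)$. Thus
$\ell(X)\le\min\{\dim X,d\}$.

Fix an abelian subscheme $\E\subseteq\A$, and let $g'$ be the relative
dimension of $\A/\E$. Let $\G^{[j]}$ be the union of all algebraic
subgroups of codimension at least $j$ in all fibres $\G_s$. Let
$\G_\E^{[j]}$ be the union of those whose identity component has image
$\E_s$ in $\A_s$. For $\E=0$ these are the affine subgroups. Finally, let
$\T_\eps\subseteq\Gm^r(\Qbar)$ be the set of points whose coordinates have
Weil height at most $\eps$.

\begin{theorem}\label{thm:main}
Let $S,\G,\E,X$ be defined over $\C$, with $X$ relatively nonspecial.
There is $\eps>0$ such that
\[
 X\cap\bigl(\G_\E^{[\ell(X)+1]}+\T_\eps\bigr)
\]
is not Zariski dense in $X$. In particular, the same holds with $\dim X$
in place of $\ell(X)$.
\end{theorem}

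The fibrewise torsion is $\G_0^{[d]}$. So Theorem~\ref{thm:main} contains
\cite[Theorem~1.1]{ND} as its case of finite subgroups and height zero.
When $\ell(X)<d-1$ it also covers all torsion cosets of all subtori of
dimension less than $d-\ell(X)$. A single $\eps$ and a single exceptional
set serve for all of them. The threshold is exact.

\begin{corollary}\label{cor:threshold}
For $X$ as in Theorem~\ref{thm:main} and $j\ge0$, the following are
equivalent:
\begin{enumerate}
\item $X\cap(\G_0^{[j]}+\T_\eps)$ is Zariski dense in $X$ for every $\eps>0$;
\item the abelian Betti map has real rank $2g$ on $X$, and $j\le\ell(X)$;
\item $X\cap\G_0^{[j]}$ is Zariski dense in $X$.
\end{enumerate}
\end{corollary}

Intersections with the subgroups themselves, without small points, belong
to the Zilber--Pink conjecture for mixed Shimura varieties. Cases in
families were proved in \cite{BC,BCGT}, and the case of a fixed abelian
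variety over $\Qbar$ in \cite{OAI}. Dill--Ottolini \cite[\S1]{DO} report
that Alp\"oge has very recently announced a proof of the whole conjecture,
and that OpenAI has released one. We have not seen those proofs and do not
use them, and we claim no priority for the case $\eps=0$. For $\eps>0$ the
translates in Theorem~\ref{thm:main} are not special, and the Zilber--Pink
conjecture makes no assertion about them. The closest earlier results for
moving abelian quotients are \cite[Theorems~1.3 and~7.5]{ND}, which treat
finite subgroups only.

\subsection{Small points in all directions and heights of monomials}
Now let the data be defined over $\Qbar$. For a function $\gamma$ on the
places of a number field put $\|\gamma\|=\sum_vn_v|\gamma_v|$, with
normalized local degrees $n_v$. For $x\in\G(\Qbar)$ let $u_{i,v}(x)$ be
minus the logarithm of the canonical norm of $x$ in the $i$th Poincar\'e
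torsor. Let $q_1,\dots,q_r$ be the sections of $\A^\vee$ defining $\G$.
For $\chi\in\R^r$ put $u_\chi=\sum\chi_iu_i$ and $q_\chi=\sum\chi_iq_i$.
We write $h$ for the Weil height and $\hh$ for N\'eron--Tate heights. The
canonical height of $x$ is $\hh(p(x))+\sum_i\|u_i(x)\|$, and $\G_\eps$ is
the set of algebraic points where it is at most $\eps$.

\begin{theorem}\label{thm:small}
Let $X$ be relatively nonspecial. Assume one of the following:
\begin{enumerate}
\item the Betti map of $p\bmod\E$ has real rank $2g'$ on $X$;
\item $\A/\E$ is isotrivial, or its geometric generic fibre is isogenous
to a product of elliptic curves.
\end{enumerate}
Then $X\cap(\G_\E^{[\ell(X)+1]}+\G_\eps)$ is not Zariski dense in $X$ for
some $\eps>0$.
\end{theorem}

An elliptic curve has only two abelian subvarieties. Applying the theorem
to $\E=0$ and to $\E=\A$ gives a statement with no restriction on the
subgroups or on the small points.

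\begin{corollary}\label{cor:elliptic}
Let $g\le1$, with $r$ and $\dim S$ arbitrary, and let $X$ be relatively
nonspecial. Then $X\cap(\G^{[\dim X+1]}+\G_\eps)$ is not Zariski dense in
$X$ for some $\eps>0$.
\end{corollary}

One would like Corollary~\ref{cor:elliptic} for every $g$. We do not prove
this. Already for $r=0$ it contains the abelian relative Bogomolov
conjecture \cite{DGH}. Moreover, our method does not let $\E$ run through
an infinite set.

Both theorems come from the next one, which allows real characters. A
sequence is \emph{generic} if it eventually leaves every proper closed
subset.

\begin{theorem}\label{thm:key}
Let $B/\Qbar$ be smooth and irreducible. Let $x$ be a relatively
nonspecial section of $\G/B$, of real mixed Betti rank $2\ell$, and suppose
that $p(x)\bmod\E$ has real Betti rank $2g'$. Suppose there are a generic
sequence $b_n\in B(\Qbar)$ and subspaces $U_n\subseteq\R^r$ of dimension
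$c$ such that
\begin{enumerate}
\item $\hh(p(x(b_n))\bmod\E)\to0$;
\item $q_\chi(b_n)|_\E=0$ in $\E_{b_n}^\vee(\Qbar)\otimes\R$ for all $\chi\in U_n$;
\item $\sup\{\|u_\chi(x(b_n))\|:\chi\in U_n,\ |\chi|\le1\}\to0$.
\end{enumerate}
Then $g'+c\le\ell$.
\end{theorem}

The case $\E=0$, $c=r$ is \cite[Theorem~1.3]{ND}. The other values of $c$
give lower bounds for the heights of all monomials in suitable coordinates.

\begin{corollary}\label{cor:monomials}
Let $X$ be relatively nonspecial, with $\ell(X)<d$. There are $\eps>0$ and
a dense open $X^\circ\subseteq X$ with the following property. Let
$x\in X^\circ(\Qbar)$ have abelian projection of finite order $N$, and
write $[N]x=(t_1,\dots,t_r)$. Then there is a set $J$ of $d-\ell(X)$
indices such that
\[
 h\Bigl(\prod_{j\in J}t_j^{a_j}\Bigr)\ge\eps N\max_j|a_j|
 \qquad\text{for all }a\in\Z^J.
\]
\end{corollary}

Such a bound for a single index is \cite[Corollary~7.6]{ND}. The
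Zilber--Pink conjecture predicts only that these monomials have positive
height.

\subsection{Method of the proof}
The points in Theorem~\ref{thm:key} can have unbounded height, and their
coordinates can grow at different rates. We attach a quotient of $\G$ to
each rate and work on the product of the corresponding bases. Each factor
is weighted by the inverse of its rate. The spaces $U_n$ then converge to a
real space of relations among the factors. We replace each factor by the
smallest subvariety through the point that has bounded degree, a field of
definition of bounded degree, and controlled height. Faltings' product
theorem shows that the point behaves on this product like a generic
sequence.

This plan, including the repetition of slower coordinates in the faster
factors, is that of OpenAI's proof for a fixed abelian variety
\cite{OAI}. It builds in turn on the method of Vojta and Faltings
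\cite{Faltings,Vojta}. Ultrapower language makes its minimality argument
automatic.

The bounded scale needs a different argument from the Ullmo--Zhang
comparison used in \cite{OAI}. We take from \cite{ND} the algebraic
quotients, the quadratic compensation of Poincar\'e norms, and the idea of
testing a radial identity against central monodromy. Here the ambient
variety moves with $n$, and no exact radial identity is available. We
therefore bound an arithmetic intersection number below by the $L^2$ norm
of an explicit radial form. Central monodromy acts on such forms by a
bounded operator, and this operator turns the radial form into one whose
norm measures a geometric degree. The resulting estimate is uniform in the
moving factors.

\subsection{Organization}
Section~\ref{sec:geometry} contains the geometric lemmas.
Section~\ref{sec:weights} proves a height inequality on weighted products,
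and Section~\ref{sec:scales} applies it to the unbounded and the bounded
scales. The theorems are proved in Section~\ref{sec:proofs}.
Section~\ref{sec:pell} treats heights of monomials and Pell equations. We
fix an inclusion $\Qbar\subseteq\C$.

\section{Marked groups and Betti leaves}\label{sec:geometry}
\subsection{Models and quotients}
A \emph{marked group} over an algebraically closed field
$\Omega\supseteq\Qbar$ is a semiabelian variety $G$ with a point $x$.
Quotients are marked by the image of $x$. We write $A$ for the abelian
quotient, $p\in A$ for the image of $x$, and $\fX(G)$ for the real
character space of the torus, with a fixed Euclidean norm. Until
Section~\ref{sec:subgroups}, all subgroups $H\subseteq G$ are connected.
There are countably many of them. If $H$ has torus $T_H$ and abelian
quotient $A_H$, then $\fX(G/H)\subseteq\fX(G)$ is the annihilator of $T_H$.

Let $\kk(G)$ be the smallest algebraically closed field of definition of
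$(G,x)$. It is the algebraic closure of the residue field of the
classifying point \cite[\S2.1]{ND}. It is an isogeny invariant, and all
subgroups of $G$ are defined over it. Let $m(G)$ be its transcendence
degree. A \emph{model} is a smooth irreducible affine $\Qbar$-variety $B$
of dimension $m(G)$ with a marked semiabelian scheme whose fibre at a
generic point $b\in B(\Omega)$ is $(G,x)$. We freely pass to isogenous
groups, finite covers, and dense affine opens. A point or subvariety of
$B_\C$ is \emph{generic} if no proper $\Qbar$-subvariety contains it.

Let $P$ be the generic Mumford--Tate group of the $1$-motive
$[\Z\xrightarrow{x}G]$ over $B$. We call $G$ \emph{nonspecial} if $P$
contains all translations of the marked vector by $H_1(G,\Q)$. The
translations by the homology of the torus are called \emph{central}. We use
four facts from \cite{ND}.

\begin{enumerate}[label=\textup{(N\arabic*)}]
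\item Relative nonspecialness is equivalent to this condition on the
classifying image. It passes to quotients, and it implies that $p$
generates $A$ \cite[Lemmas~2.2 and~2.4, Proposition~3.4]{ND}.

\item Let $G$ be nonspecial and let $Y\subseteq B_\C$ be irreducible and
generic. Then $Y$ is Hodge generic, so its connected algebraic monodromy
group $M_Y$ is normal in $P$ \cite{Andre}. There is a subgroup
$H\subseteq G$ with $\dim Y\le m(G)-m(G/H)$ such that the central
translations in $M_Y$ are those by $H_1(T_H)$
\cite[Lemma~3.1, Proposition~3.4]{ND}. For an abelian subvariety
$E\subseteq A$, the Betti map of $p\bmod E$ has constant complex rank
\[
 a_E(H):=\dim(A_H+E)/E
\]
on each $M_Y$-orbit in the period domain. This is \cite[Lemma~2.8]{ND}
applied to $A/E$.

\item A nonspecial family over $\Qbar$ or $\C$ of real mixed rank $2\ell$
has a quotient by a subgroup $H$ whose classifying image has dimension at
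most $\ell-\dim H$ \cite[Proposition~3.6]{ND}.

\item Homomorphisms $\varphi$ satisfy
$u_{\chi,v}(\varphi(x))=u_{\varphi^*\chi,v}(x)$. In particular $u_\chi$ is
additive on each fibre. A fixed homomorphism of abelian schemes multiplies
$\hh$ by at most a constant, and the reverse bound holds if its kernel is
finite \cite[Lemma~4.4 and its proof]{ND}.
\end{enumerate}

It will be useful to record elements of the ground field as toric
coordinates.

\begin{lemma}\label{lem:coordinate}
Let $(\G,x)$ be a nonspecial family over a smooth irreducible $B/\Qbar$,
and let $\alpha$ be a nonconstant rational function on $B$. There is
$a\in\Qbar$ such that $(\G\times\Gm,(x,\alpha-a))$ is nonspecial.
\end{lemma}
\begin{proof}
Choose $a$ so that $\alpha-a$ vanishes on a divisor of $B$. A small loop
around this divisor acts trivially on the old $1$-motive and by a nonzero
central translation in the new coordinate. So the new Mumford--Tate group
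contains that line of translations. It also surjects onto $P$. A lift of an
old translation acts trivially on $H_1(G)\oplus\Q(1)$, and is therefore a
translation. Hence all translations occur.
\end{proof}

\subsection{Compensated theta functions}\label{sec:theta}
Descend $B$ to a number field $F$. Choose $N_0\ge2$ and a ring
$R=\mathcal O_F[1/N_0][z_1,\dots,z_l]$ with $R\otimes\Q=F[B]$ and all
$z_j\ne0$. A \emph{function} on $B$ means a collection of real functions on
the spaces $B(\C_v)$, one for each place $v$. It is \emph{elementary} if it
has the form $N^{-1}\log\max_j|s_j|_v$, where the nonzero elements $s_j$
generate the unit ideal of $R$. Put
\[
 \eta_v=\log\|(1,N_0,N_0^{-1},z_1,\dots,z_l)\|_v,
\]
with the sup norm at finite places and the Euclidean norm at infinite ones.

Let $\N(B)$ consist of the functions $\Psi$ such that, for every $\eps>0$,
some elementary $\Psi'$ satisfies $|\Psi-\Psi'|\le\eps\eta$. This cone is
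closed under maxima, and its elements are $O(\eta)$. It contains the
indicator $\one$ of the infinite places, which is a multiple of
$\log\max(1,|2|_v)$. It also contains $\eta$: use the monomials of degree
$N$, multiplied by the integer parts of the square roots of the multinomial
coefficients.

Fix an abelian subvariety $E\subseteq A$ and a subspace
$\fN\subseteq\fX(G)$. After an isogeny, $A=A'\times E$ with both factors
principally polarized. Write $p=(p',p'')$ and $q_\chi=(q'_\chi,q''_\chi)$.
After localizing $R$, trivialize the Poincar\'e bundles of all pairs among
$p',q'_1,\dots,q'_r$, and likewise on $E$. The canonical metrics give a
symmetric bilinear pairing $\langle y,y'\rangle$ on formal real
combinations of these sections, with values in functions on $B$. We choose
signs and trivializations so that
\[
 u_\chi=\langle p',q'_\chi\rangle+\langle p'',q''_\chi\rangle .
\]
Tate's limit argument \cite[Theorem~6.1.1]{YZ}, started from generating
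sections of a power of the theta bundle, shows that
$\theta(y):=\langle y,y\rangle$ lies in $\N(B)$ for integral $y$. By
homogeneity and continuity this holds for real $y$. The sum
$\sum_vn_v\theta(y)_v$ is $\hh(y)$.

For an orthonormal basis $(\psi_j)$ of $\fN$, put
\[
 L=\theta(p')+\sum_j\theta(q''_{\psi_j}),\qquad
 Q=\theta(p'')+\sum_j\theta(q'_{\psi_j}),\qquad \omega=\ddc L .
\]
These do not depend on the basis. The form $\omega$ on $B(\C)$ is
real-analytic and semipositive. The next lemma adapts
\cite[Lemma~4.2]{ND}; on $E$ the roles of $p$ and $q$ are exchanged.

\begin{lemma}\label{lem:compensation}
If $\chi\in\fN$, $|\chi|\le1$ and $\eps\in\R$, then
$L+\eps u_\chi+\eps^2Q\in\N(B)$. Both $\ddc u_\chi$ and the differential of
the Betti map of $p\bmod E$ restrict to zero on $\ker\omega$.
\end{lemma}
\begin{proof}
Take $\psi_1$ proportional to $\chi$. Subtracting
$\theta(p'+\frac\eps2q'_\chi)+\theta(q''_\chi+\frac\eps2p'')$ from
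$L+\eps u_\chi+\eps^2Q$ leaves a nonnegative combination of functions
$\theta(y)$. This proves the first claim. On $\ker\omega$ it gives
$\eps\,\ddc u_\chi+\eps^2\ddc Q\ge0$ for all $\eps$, so $\ddc u_\chi=0$
there. Finally $\omega$ dominates the Betti form $\ddc\theta(p')$, whose
kernel is tangent to the Betti fibres.
\end{proof}

\subsection{Dimensions of leaves in a product}
Take such data for nonspecial marked groups $G_0,\dots,G_k$, and let $U$ be
a real or complex subspace of $\bigoplus_i\fN_i\otimes\C$. For a product of
subgroups $H=\prod H_i$ define
\[
 \delta_U(H)=\sum_i\bigl(m(G_i)-m(G_i/H_i)-a_{E_i}(H_i)\bigr)-\rank(U|T_H).
\]
Let $Z=\prod Z_i$, with $Z_i\subseteq B_{i,\C}$ irreducible and generic. On
the smooth locus of $Z_i$ where $\omega_i$ has maximal rank, its kernel
$\F_i$ is tangent to a foliation with complex leaves. Put
$\F=\bigoplus\F_i$. Let $\kappa(U)$ be the generic, that is minimal,
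dimension of the common kernel in $\F$ of the forms
$\sum_i\partial u_{\chi_i}$ with $\chi\in U$.

We use weak mixed Ax--Schanuel \cite{GK,Chiu} in the form of
\cite[\S3.2]{ND}. Let $\mathcal L$ be an irreducible analytic germ in the
period domain, let $Y$ be the Zariski closure of its image, and let $O$ be
the $M_Y$-orbit containing it. Then
\begin{equation}\label{eq:AS}
 \dim Y\ge\dim\mathcal L+\dim O-\dim\mathcal L^{\mathrm{Zar}}.
\end{equation}

\begin{proposition}\label{prop:leaves}
One has $\kappa(U)\le\max_H\delta_U(H)$.
\end{proposition}
\begin{proof}
We may take $U$ complex. First let $k=0$. Choose a generic smooth point of
$Z$ at which all ranks are maximal. On the leaf of $\F$ through it, the
forms $\partial u_\chi$ are closed and holomorphic by
Lemma~\ref{lem:compensation}. Their common kernel integrates to a germ
$\mathcal L$ of dimension $\kappa(U)$, which we lift to the period domain.
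Let $Y$ and $O$ be as in \eqref{eq:AS}, and let $H$ be given by (N2).

In period coordinates \cite[\S5.1]{ND},
\begin{equation}\label{eq:u}
 u=\frac\pi{\sqrt{-1}}\Bigl(\mathsf t-\bar{\mathsf t}
 -(\mathsf w-\bar{\mathsf w})(\tau-\bar\tau)^{-1}(\mathsf z-\bar{\mathsf z})\Bigr).
\end{equation}
Let $u^\circ$ be the rational function obtained by freezing the barred
variables at the chosen point. For $\chi\in U$ the function $u_\chi$ is
antiholomorphic on $\mathcal L$, so $u^\circ_\chi$ is constant on
$\mathcal L$. The germ also lies in a Betti fibre of $p\bmod E$. That fibre
has algebraic equations, has codimension $a_E(H)$ in $O$, and is stable
under the translations $\xi\in H_1(T_H,\C)$. Such a translation adds
$\pi\chi(\xi)/\sqrt{-1}$ to $u^\circ_\chi$. Hence
\[
 \dim O-\dim\mathcal L^{\mathrm{Zar}}\ge a_E(H)+\rank(U|T_H).
\]
Now \eqref{eq:AS} and (N2) give $\dim\mathcal L\le\delta_U(H)$.

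For $k>0$ we use induction. Put $Z'=\prod_{i\ge1}Z_i$ and
$\F'=\bigoplus_{i\ge1}\F_i$. At a point of $Z'$ let $\Pi\subseteq U^*$ be
the image of $\F'$. For $H_0\subseteq G_0$ let $\Lambda\subseteq U^*$ be
the image of $H_1(T_{H_0},\C)$. By real analyticity we can choose the point
so that $\dim(\Pi+\Lambda)$ is maximal for each of the countably many
$H_0$.

Apply the case $k=0$ to the projection of $\Pi^\perp$ to the factor $0$. It
gives $H_0$ such that, with $\phi=m(G_0)-m(G_0/H_0)-a_{E_0}(H_0)$,
\begin{align*}
 \kappa(U)&\le(\dim\F'-\dim\Pi)+\phi-\dim\bigl((\Pi+\Lambda)/\Pi\bigr)\\
 &=\phi-\dim\Lambda+\bigl(\dim\F'-\dim((\Pi+\Lambda)/\Lambda)\bigr).
\end{align*}
The last bracket is $\kappa(U')$ on $Z'$, where $U'$ is the projection of
$\Lambda^\perp$ to the other factors. It is at most some $\delta_{U'}(H')$.
Since $\rank(U|T_{H_0\times H'})=\dim\Lambda+\rank(U'|T_{H'})$, we obtain
$\kappa(U)\le\delta_U(H_0\times H')$.
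\end{proof}

\subsection{Central monodromy as a bounded operator}
Return to one model $B$, with $\F=\ker\omega$ and $\rho$ the maximal rank
of $\omega$. Let $\mathcal V$ be the finite-dimensional space of formal
expressions
\[
 \vartheta=\vartheta_0+\sum_{j=1}^ru_j\vartheta_j ,
\]
where each $\vartheta_j$ is an exterior polynomial in
$\partial u_1,\dots,\partial u_r$ with complex coefficients. For
$\xi\in\R^r$ put $D_\xi\vartheta=\sum_j\xi_j\vartheta_j$. Let $|\vartheta|$
be the norm of $\vartheta|_\F$ for the K\"ahler metric $\ddc\eta$, and put
$\sigma=\omega^\rho\wedge(\ddc\eta)^{\dim B-\rho}$.

\begin{lemma}\label{lem:operator}
Let $\xi$ be a central translation in the connected monodromy group $M_B$.
For every large $R_0$ there is $C$ such that
\[
 \int_{\eta\le R_0}|D_\xi\vartheta|^2\,d\sigma\le
 C\int_{\eta\le R_0}|\vartheta|^2\,d\sigma
 \qquad(\vartheta\in\mathcal V).
\]
\end{lemma}
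\begin{proof}
Both sides are semipositive Hermitian forms on $\mathcal V$. So it suffices
to show that $\omega^\rho\wedge\vartheta=0$ implies
$\omega^\rho\wedge D_\xi\vartheta=0$. We argue as in
\cite[Proposition~5.3]{ND}, following \cite[\S5.2]{ACZ}.

Use algebraic \'etale coordinates near a point $s_0$. The coefficients of
$\omega^\rho\wedge\vartheta$ are rational functions of the first jet $j(s)$
of the period map and of $\overline{j(s)}$. Their denominators are powers
of $\det(\tau-\bar\tau)$. Expanding in $s$ and $\bar s$ shows that the
numerators also vanish at $(j(s),\overline{j(s_0)})$. By analytic
continuation they vanish at $(\gamma j(s_0),\overline{j(s_0)})$ for every
monodromy transformation $\gamma$. This is an algebraic condition on
$\gamma$, so it holds for $\gamma=\xi$. By \eqref{eq:u}, that translation
adds $\pi\xi/\sqrt{-1}$ to $u$ and changes neither $\omega$ nor
$\partial u$. Subtracting the identity for $\gamma=1$ gives the claim at
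$s_0$.
\end{proof}

\section{Weighted heights and the product theorem}\label{sec:weights}
\subsection{Weighted systems}
Fix a nonprincipal ultrafilter on the indices $n$. Limits, the symbols $O$
and $o$, and the words ``almost all'' refer to it. Let $\Omega$ be the
ultrapower of $\Qbar$. A generic sequence in $B(\Qbar)$ defines a generic
point of $B(\Omega)$. We usually omit the index $n$.

\begin{definition}\label{def:system}
A \emph{weighted system} consists of nonspecial marked groups
$G_0,\dots,G_k$ over $\Omega$, abelian subvarieties $E_i\subseteq A_i$, and
sequences $w_i$ of positive rational numbers, such that
\begin{enumerate}
\item $w_0\le1$ and $w_{i+1}/w_i\to0$;
\item every element of $\kk(G_i)$ has height $O(1/w_i)$;
\item $w_i\hh(p_i\bmod E_i)\to0$.
\end{enumerate}
\end{definition}

Choose models $(B_i,b_i)$ over one number field $F$, and put $b=(b_i)$.
Apply Section~\ref{sec:theta} with
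\[
 \fN_i=\{\chi\in\fX(G_i):w_i\hh(q_\chi|_{E_i})\to0\},\qquad
 \fN=\bigoplus\fN_i .
\]
On $\prod B_i$ put
\[
 L=\sum w_iL_i,\quad Q=\sum w_iQ_i,\quad\eta=\sum w_i\eta_i,\quad
 u^w_\chi=\sum w_iu_{\chi_i},
\]
and $\omega=\ddc L$. We regard these as functions of the weights too. Such
a function is \emph{elementary} if it is a finite maximum
$\max_a\sum_iw_i\Psi_{ia}$, with $\Psi_{ia}$ elementary on $B_i$. Let $\N$
be the cone of functions that are, for each $\eps>0$, within $\eps\eta$ of
one elementary function for all weights. For $\Psi$ in the span of $\N$ put
\[
 \hgt(\Psi)=\lim\sum_vn_v\Psi_v(b).
\]
This is finite, and $\hgt(L)=0$.

Call $\Psi$ \emph{compensable} if $L+\eps\Psi+C\eps^2Q\in\N$ for some
$C\ge0$ and all $\eps>0$. Then $\ddc\Psi\ge0$ on $\ker\omega$ wherever
$\Psi$ is smooth. Elements of $\N$ are compensable. For a finite tuple $y$
of functions $u^w_\chi$ with $\chi\in\fN$, so are the Euclidean norm $|y|$
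and
\[
 |y|_+=(|y|^2+w_0^2\one)^{1/2}.
\]
Indeed each is the maximum of $u^w_\chi+\lambda w_0\one$ over a compact set
of pairs $(\chi,\lambda)$ with $\lambda\ge0$, so
Lemma~\ref{lem:compensation} applies.

Let $\Omega_i\subseteq\Omega$ consist of the elements of bounded degree
over $\Q$ and of height $O(w_0/w_i)$. This is an algebraically closed
field. Let $Z_i$ be the smallest $\Omega_i$-subvariety of $B_i$ containing
$b_i$. By Northcott's theorem $\Omega_0=\Qbar$, so $Z_0=B_0$. Put
\[
 Z=\prod Z_i,\qquad e_i=\dim Z_i,\qquad e=\sum e_i,\qquad W=\prod w_i^{e_i}.
\]
The variety $Z$ is represented by geometrically irreducible products
$Z_n=\prod Z_{i,n}$ over number fields $F_n\supseteq F$ of bounded degree.
Their Chow forms show that $Z_{i,n}$ has bounded degree and height
$O(w_0/w_i)$.

\subsection{Intersection numbers}
An element of $\N$ is the Green function of a strongly nef adelic divisor
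on $Z_n$ with trivial interior part. We use the following properties of
the multilinear geometric and normalized arithmetic intersection numbers.

\begin{enumerate}[label=\textup{(Y\arabic*)}]
\item Both are nonnegative on $\N$. They remain so if one argument is
replaced by a function $\Phi\ge0$ in the span of $\N$
\cite[Proposition~4.1.1]{YZ}. Subtracting compactly supported test
functions from $\Phi$ shows that the arithmetic number
$\Phi\Psi_1\cdots\Psi_e$ is then at least
$[F_n:\Q]^{-1}\int_{Z_n(\C)}\Phi\bigwedge_j\ddc\Psi_j$.

\item Suppose $\Psi,\Phi\in\N$ satisfy $\Psi^{e+1}>(e+1)\Psi^e\Phi$
arithmetically. Then there are $a\ge1$ and $0\ne s\in F_n[Z_n]$ with
$\log|s|_v\le a(\Psi-\Phi)_v$ for all $v$ \cite[Theorem~5.2.2]{YZ}.

\item The geometric number $\Psi_1\cdots\Psi_e$ is the total mass of
$\bigwedge_j\ddc\Psi_j$, on $Z_n(\C)$ \cite[Lemma~5.4.4]{YZ} and on any
complex subvariety \cite[Theorem~1.2]{Guo}.
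\end{enumerate}

On $Z_n$ we have $\eta^e=O(W)$ geometrically and $\eta^{e+1}=O(w_0W)$
arithmetically. By (Y1), the limits
\[
 I(\Psi_1\cdots\Psi_e)=\lim\frac{\Psi_1\cdots\Psi_e}{W},\qquad
 \hI(\Psi_0\cdots\Psi_e)=\lim\frac{\Psi_0\cdots\Psi_e}{w_0W}
\]
are therefore finite, and they are continuous on $\N$. Also
$\hI(w_0\one\Psi_1\cdots\Psi_e)=I(\Psi_1\cdots\Psi_e)$.

Embed a finitely generated field of definition of $Z$ into $\C$ over
$\Qbar$. The factors of $Z_\C$ are generic. Let $\rho$ be the maximal rank
of $\omega$ on $Z_\C$. For $U\subseteq\fN$ put
\[
 f=e-\rho,\qquad \nu(U)=f-\kappa(U),
\]
with $\kappa$ computed on $Z_\C$. Thus $\nu(U)$ is the generic rank on $\F$
of the forms attached to $U$. The geometric limits are governed by these
ranks. Part (i) below is a version of Vojta's homogeneity theorem
\cite[\S5]{Vojta}.

\begin{lemma}\label{lem:degrees}
\leavevmode
\begin{enumerate}
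\item $I(\Psi_1\cdots\Psi_e)=\int_{Z_\C}\bigwedge_j\ddc\Psi_j$, where all
weights on the right are set equal to $1$.
\item Every value of $I$ containing $L^{\rho+1}$ is zero. For almost all
$n$, the form $\omega$ has rank at most $\rho$ on $Z_n(\C)$.
\item Let the characters in a tuple $y$ span $U$. Then
$I(L^\rho|y|^j\eta^{f-j})$ is positive for $j\le\nu(U)$ and zero for
$j>\nu(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we may assume by continuity and (Y3) that the $\Psi_j$ are
elementary, and by scaling that the weights are integers. The regular
functions used in the factor $i$ define a rational map $s_i$ from $Z_{i,n}$
to a torus. The $\Psi_j$ are pullbacks of fixed toric divisors by
$\prod_i[w_i]\circ s_i$. Their intersection number depends only on the
tropicalization of the image cycle. For a cycle of dimension $e_i$,
pushforward by $[w_i]$ multiplies the tropicalization by $w_i^{e_i}$
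\cite[Theorem~1.1]{ST}. So the number is $W$ times its value at weights
$1$. That value is a constructible function of the subvariety. It is
therefore the same on $Z_\C$ and on almost all $Z_n$, and (Y3) gives (i).

The first claim in (ii) follows. Moreover $\rho$ is the largest integer
with $I(L^\rho\eta^{e-\rho})>0$, so it does not depend on the embedding
into $\C$. Spread $Z$ out to a family over a $\Qbar$-variety, smooth on a
fibrewise dense open set. Then $\omega^{\rho+1}$ vanishes on the fibres
over all generic complex points. These points are analytically dense, so it
vanishes on every fibre. Almost all $Z_n$ are such fibres.

For (iii), replace $|y|$ by $|y|_+$, which has the same geometric divisor.
The components of $y$ are pluriharmonic along $\F$, and $|y|_+$ is strictly
convex in $y$. So $\ddc|y|_+$ is semipositive of generic rank $\nu(U)$ on
$\F$. Now use (i).
\end{proof}

\subsection{The height inequality}
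We need Faltings' product theorem \cite[\S3]{Faltings}, in the following
qualitative form of \cite[\S1, Corollary]{Evertse}. Given block sizes
$e_i$ and $\eps>0$, there is $C$ with this property. Let $\mathsf P\ne0$ be
a polynomial over a number field $F'$, of degree at most $d_i$ in the $i$th
block of variables, where $d_i/d_{i+1}\ge C$. Suppose that its Taylor
coefficients $\mathsf P_J$ at a point $(t_i)$ vanish whenever
$\sum|J_i|/d_i<\eps$. Then some $t_i$ lies on a proper subvariety of degree
at most $C$ and height at most $C(d_0+h(\mathsf P))/d_i$, defined over an
extension of $F'$ of degree at most $C$. Empty blocks are omitted, and the
case of one block follows by adding an unused variable.

\begin{proposition}\label{prop:height}
If $\Psi,\Phi\in\N$ and $\hI(\Psi^{e+1})>(e+1)\hI(\Psi^e\Phi)$, then
$\hgt(\Psi)\ge\hgt(\Phi)$.
\end{proposition}
\begin{proof}
By continuity we may assume that $\Psi$ and $\Phi$ are elementary. For
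almost all $n$, take $a$ and $s$ as in (Y2). After replacing $s$ by a
power, the $aw_i$ are integers. Constants below do not depend on $n$.

\emph{The index of $s$.} Choose finite surjections
$t_i:Z_i\to\mathbf A^{e_i}$ over $\Omega_i$. They are \'etale at the
generic points $b_i$. The integral equations of the coordinates give
\[
 \eta_{i,v}\le C\log^+\|t_i\|_v+\gamma_{i,v}\quad\text{on }Z_{i,n},
 \qquad\|\gamma_i\|=O(w_0/w_i).
\]
Let $\mathsf P$ be the norm of $s$ under $t=(t_i)$. It is a nonzero
polynomial over $F_n$. Since $\log|s|\le Ca\eta$, its degree in $t_i$ is at
most $d_i=C'aw_i$. Cauchy's inequality on the unit polydiscs gives
$h(\mathsf P)=O(aw_0)$.

Define the index of a power series as the least value of $\sum|J_i|/d_i$
over its nonzero coefficients. If the index of $\mathsf P$ at $t(b)$ did
not tend to zero, the product theorem would put some $t_i(b_i)$ on a proper
subvariety defined over $\Omega_i$. This contradicts the definition of
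$Z_i$. The function $\mathsf P/s$ is integral over the polynomial ring, so
it is regular at the smooth point $b$. Therefore the expansion of $s$ in
$t-t(b)$ has a coefficient $s_J\ne0$ with $|J_i|=o(aw_i)$ for all $i$.

\emph{Radii of convergence.} Let $\varphi$ be a coordinate $z_j$ of $B_i$,
or one of the finitely many regular functions on $B_i$ that define $\Psi$
and $\Phi$. By genericity, $\varphi(b_i)$ is nonzero and is a simple root
of the minimal polynomial of $\varphi$ over $\Omega_i[t_i]$. So
$Y=\varphi/\varphi(b_i)-1$ satisfies a polynomial equation
\[
 Y=\sum_{(K,l)\ne(0,0),(0,1)}\gamma_{K,l}\,(t_i-t_i(b_i))^K\,Y^l .
\]
Its coefficients lie in $\Omega_i(b_i)$ and have height $O(1/w_i)$. Let
$M_{i,v}$ be the maximum of $1$ and of all the $|\gamma_{K,l}|_v$, over all
$\varphi$. Then $\|\log M_i\|=O(1/w_i)$.

On the polydisc $\|t_i-t_i(b_i)\|_v\le\beta^2M_{i,v}^{-2}$, the right side
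is a contraction of the disc $|Y|_v\le\beta M_{i,v}^{-1}$. Here $\beta<1$
is arbitrary for finite $v$, and is a small constant for infinite $v$. Thus
the local inverse of $t_i$ converges on this polydisc. There each
$|\varphi|_v$ is constant for finite $v$, and varies by a factor
$1+O(\beta)$ for infinite $v$.

\emph{The product formula.} Let $\beta\to1$ at the finite places. Cauchy's
inequality gives
\[
 \log|s_J|_v\le a(\Psi-\Phi)_v(b)+2\sum_i|J_i|\log M_{i,v}
 +\bigl(Ca\beta+2|J|\log\beta^{-1}\bigr)\one .
\]
Sum over $v$, divide by $a$, and take the limit in $n$. We obtain
$0\le\hgt(\Psi-\Phi)+C\beta$. Now let $\beta\to0$.
\end{proof}

The proposition yields analogues of the inequalities of Zhang and Vojta.

\begin{corollary}\label{cor:height}
Let $\Psi,\Phi\in\N$.
\begin{enumerate}
\item If $w_0=1$, then $\hI(\Psi^{e+1})\le(e+1)\hgt(\Psi)I(\Psi^e)$.
\item If $w_0\to0$ and $I(\Psi^e)>eI(\Psi^{e-1}\Phi)$, then
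$\hgt(\Psi)\ge\hgt(\Phi)$. For $e=0$ the condition on $I$ is empty.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), take $\Phi=\lambda\one$ with $\lambda>\hgt(\Psi)$. For (ii), add
$\lambda w_0\one$ to $\Psi$. This leaves $\hgt(\Psi)$ unchanged, and it
increases $\hI(\Psi^{e+1})-(e+1)\hI(\Psi^e\Phi)$ by
$(e+1)\lambda\bigl(I(\Psi^e)-eI(\Psi^{e-1}\Phi)\bigr)$. Take $\lambda$
large.
\end{proof}

\section{Relations among separated scales}\label{sec:scales}
In a weighted system, call $\chi\in\fN$ \emph{null} if
$\|u^w_\chi(b)\|\to0$. Call it \emph{convergent} if
$\|u^w_\chi(b)-\gamma_\chi\|\to0$ for a function $\gamma_\chi$ independent
of $n$. The limit $\gamma_\chi$ is linear in $\chi$.

\subsection{Unbounded scales}
When all scales are unbounded, the relations force a definite quotient to
have smaller height.

\begin{proposition}\label{prop:unbounded}
Suppose $w_0\to0$, and let $U\subseteq\fN$ be a space of convergent
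characters. Then $\delta_U$ attains its maximum at an $H$ such that, for
each $i$, every element of $\kk(G_i/H_i)$ has height $o(1/w_i)$.
\end{proposition}
\begin{proof}
First suppose that $U$ is null and $\delta_U\le0$. We claim that
$\hgt(\eta)=0$. Let $y$ be the tuple attached to a basis of $U$.
Proposition~\ref{prop:leaves} gives $\kappa(U)=0$, so $I(L^\rho|y|^f)>0$ by
Lemma~\ref{lem:degrees}. For $\Psi=L+\eps|y|+C\eps^2Q\in\N$, the same lemma
gives
\[
 I(\Psi^e)=\binom e\rho I(L^\rho|y|^f)\,\eps^f+O(\eps^{f+1}),\qquad
 I(\Psi^{e-1}\eta)=O(\eps^{f-1}).
\]
So Corollary~\ref{cor:height}(ii) applies to $\Phi=\lambda\eps\eta$, for a
fixed $\lambda>0$ and all small $\eps$. It gives
$\lambda\eps\hgt(\eta)\le\hgt(\Psi)=O(\eps^2)$, which proves the claim.

In general, choose $H$ of largest dimension among those maximizing
$\delta_U$. Replace $G_i$ by $G_i/H_i$, the subvariety $E_i$ by its image,
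and $U$ by $\overline U=U\cap\bigoplus\fX(G_i/H_i)$. By (N1) and (N4), this
is again a weighted system with a space of convergent characters. For
$H'\supseteq H$ we have
$\delta_U(H')=\delta_U(H)+\delta_{\overline U}(H'/H)$. We may therefore
assume that $\delta_U(H)\le-1$ for every $H\ne0$, and we must prove
$\hgt(\eta)=0$.

Suppose $\hgt(\eta)>0$. Our hypotheses involve only countably many
conditions. So there is an ordinary subsequence along which the $b_i$ are
generic and all the stated limits hold. Put $l=\dim U+1$. Choose indices
$n_1<\dots<n_l$ in this subsequence, depending on $n$ and tending to
infinity, with $w_0(n_{j+1})/w_k(n_j)\to0$. The points with these indices
form a weighted system with $l(k+1)$ factors. In it $\hgt(\eta)>0$, and the
space
\[
 U^{(l)}=\{(\chi^1,\dots,\chi^l)\in U^l:\chi^1+\dots+\chi^l=0\}
\]
is null.

For $H=(H^1,\dots,H^l)$ we have
$\delta_{U^{(l)}}(H)\le\sum_j\delta_U(H^j)+\dim U$. This is negative if no
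$H^j$ is zero. If some $H^j$ is zero, the term $\dim U$ can be dropped,
because $U^{(l)}$ projects onto the other $l-1$ copies of $U$. Thus
$\delta_{U^{(l)}}\le0$, and the first paragraph gives a contradiction.
\end{proof}

\subsection{The bounded scale}
Now let $w_0=1$, and let $\mathsf C$ be the space of central translations
in the connected monodromy group of $B_0$. Each relation that involves
$\mathsf C$ lowers the dimension of the leaves by one.

\begin{proposition}\label{prop:bounded}
Let $U\subseteq\fN$ be a space of null characters, and put
$U'=\{\chi\in U:\chi_0(\mathsf C)=0\}$. Then
$\kappa(U)=\kappa(U')-\dim(U/U')$.
\end{proposition}
\begin{proof}
By induction, it suffices to prove $\nu(U)>\nu(U\cap\xi^\perp)$ when
$\xi\in\mathsf C$ is not annihilated by $U$. Suppose both ranks equal
$\nu$. Choose $\chi^1,\dots,\chi^\nu\in U\cap\xi^\perp$ whose forms are
generically independent on $\F$. Choose $\chi^0\in U$ with
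$\chi^0_0(\xi)=1$. Put $y_j=u^w_{\chi^j}$ and $y=(y_0,\dots,y_\nu)$. Then
$\hgt(|y|)=0$.

\emph{Step 1: two arithmetic intersections vanish.} Apply
Corollary~\ref{cor:height}(i) to $L+\eps\eta$. The right side is
$O(\eps^{f+1})$, and the left side is at least
$\eps^f\hI(L^{\rho+1}\eta^f)$. So $\hI(L^{\rho+1}\eta^f)=0$. By (Y1), every
value of $\hI$ containing $L^{\rho+1}$ is zero. Consequently, for
compensable $\Psi_0,\dots,\Psi_f$,
\begin{equation}\label{eq:replace}
 \hI(L^\rho\Psi_0\cdots\Psi_f)=\lim_{\eps\to0^+}\eps^{-f-1}
 \hI\Bigl(L^\rho\prod_j(L+\eps\Psi_j+C\eps^2Q)\Bigr)\ge0 .
\end{equation}

Next apply Corollary~\ref{cor:height}(i) to
$L+\eps(|y|+\lambda\eta)+C\eps^2Q$, divide by $\eps^{f+1}$, and let
$\eps\to0$. With Lemma~\ref{lem:degrees}(iii) we get, as $\lambda\to0^+$,
\[
 \hI\bigl(L^\rho(|y|+\lambda\eta)^{f+1}\bigr)
 \le C\lambda\,I\bigl(L^\rho(|y|+\lambda\eta)^f\bigr)=O(\lambda^{f-\nu+1}).
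\]
The left side is a polynomial in $\lambda$ with nonnegative coefficients.
Hence
\begin{equation}\label{eq:vanish}
 \hI(L^\rho|y|^{\nu+1}\eta^{f-\nu})=0 .
\end{equation}

\emph{Step 2: the archimedean term.} Let $\Phi\ge0$ and
$\Psi_1,\dots,\Psi_f$ be compensable. Replace $\Psi_j$ by
$L+\eps\Psi_j+C\eps^2Q$ as in \eqref{eq:replace}, and apply (Y1). On
$Z_n(\C)$ the form $\omega$ has rank at most $\rho$, and $\ddc\Psi_j$ and
$\ddc Q$ are semipositive on its kernel. So the terms containing $Q$ may be
dropped from the integral, and
\begin{equation}\label{eq:local}
 \lim W^{-1}\int\Phi\,\omega^\rho\wedge\bigwedge_j\ddc\Psi_j
 \le C\,\hI(L^\rho\Phi\Psi_1\cdots\Psi_f).
\end{equation}
We integrate over the open part of $Z_n(\C)$ where the variety and the
functions are smooth. The constant is a bound for $[F_n:\Q]$.

Put $\sigma_n=W^{-1}\omega^\rho\wedge(\ddc\eta)^f$, and measure forms by
their restriction to $\ker\omega$ in the metric $\ddc\eta$. Define
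\[
 \Xi=\sum_{j=0}^\nu(-1)^jy_j\bigwedge_{l\ne j}\partial y_l,\qquad
 \Xi_0=\partial y_1\wedge\dots\wedge\partial y_\nu .
\]
The $y_j$ are pluriharmonic along $\ker\omega$, and the Hessian of $|y|$
has adjugate matrix $|y|^{-\nu-2}yy^{\mathsf t}$. So, where $y\ne0$, the
measure
\[
 W^{-1}|y|\,\omega^\rho\wedge(\ddc|y|)^\nu\wedge(\ddc\eta)^{f-\nu}
\]
is a fixed positive multiple of $|y|^{-\nu-1}|\Xi|^2\sigma_n$. Equations
\eqref{eq:vanish} and \eqref{eq:local} give
\begin{equation}\label{eq:radial}
 \int_{y\ne0}|y|^{-\nu-1}|\Xi|^2\,d\sigma_n\longrightarrow0 .
\end{equation}

\emph{Step 3: mass remains in a bounded region.} The measure
\[
 \mu_n=W^{-1}\omega^\rho\wedge\bigwedge_{j=1}^\nu\ddc|y_j|_+\wedge(\ddc\eta)^{f-\nu}
\]
is a fixed positive multiple of
$\prod_{j\ge1}(1+y_j^2)^{-3/2}|\Xi_0|^2\sigma_n$. Its mass has a positive
limit, by (Y3), Lemma~\ref{lem:degrees}(i), and the choice of the $\chi^j$.
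By \eqref{eq:local}, the integrals $\int\eta\,d\mu_n$ are bounded. Hence
$\lim\mu_n\{\eta\le R_0\}>0$ for some large $R_0$.

Write $Z_n=B_0\times Z'_n$, and put
\[
 \mathcal K_n=\{\eta_0\le R_0\}\times\Bigl\{\sum_{i\ge1}w_i\eta_i\le R_0\Bigr\}.
\]
This set contains $\{\eta\le R_0\}$, and $|y|\le C\eta$ is bounded on it
independently of $n$. With \eqref{eq:radial} we obtain
\begin{equation}\label{eq:contrast}
 \lim\int_{\mathcal K_n}|\Xi|^2d\sigma_n=0,\qquad
 \lim\int_{\mathcal K_n}|\Xi_0|^2d\sigma_n>0 .
\end{equation}

\emph{Step 4: central monodromy.} Since $\sigma_n\ne0$, the maximal rank of
$\omega$ on $Z_n(\C)$ is exactly $\rho$. So $\sigma_n$ is the product of
the fixed measure $\sigma$ on $B_0(\C)$ and a positive measure on
$Z'_n(\C)$. Almost everywhere, $\ker\omega$ is an orthogonal sum
$\F_0\oplus\F'$.

Fix a point of $Z'_n(\C)$ and an orthonormal basis $(\epsilon_a)$ of the
exterior algebra of $\F'^*$ there. The faster factors contribute constants
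to $y_j$ and constant covectors to $\partial y_j$. Therefore
$\Xi=\sum_a\vartheta_a\wedge\epsilon_a$ with $\vartheta_a\in\mathcal V$. We
have $D_\xi y_0=1$ and $D_\xi y_j=0$ for $j\ge1$, so
$\Xi_0=\sum_aD_\xi\vartheta_a\wedge\epsilon_a$. Apply
Lemma~\ref{lem:operator} to each $\vartheta_a$, sum over $a$, and integrate
over the second factor of $\mathcal K_n$. This gives
\[
 \int_{\mathcal K_n}|\Xi_0|^2d\sigma_n\le C\int_{\mathcal K_n}|\Xi|^2d\sigma_n
\]
with $C$ independent of $n$, contradicting \eqref{eq:contrast}.
\end{proof}

\section{Small characters, subgroups, and complex coefficients}\label{sec:proofs}
\subsection{The bound for small characters}
We now build a weighted system from the sequence in Theorem~\ref{thm:key}
and add up the contributions of its scales.

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $(G,x)$ and $E$ be the fibres at $(b_n)\in B(\Omega)$. Passing to a
quotient $G/H$ preserves the hypotheses, and lowers $g'+c$ by at most
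$\dim H$. By (N3), it suffices to prove $g'+c\le m$, where $m=m(G)$.

\emph{The scales.} Put $K=\kk(G)$. For a sequence $\lambda\ge1$, the
elements of $K$ of height $O(\lambda)$ form an algebraically closed
subfield. These subfields are totally ordered, so they form a finite chain
\[
 K_0\subsetneq K_1\subsetneq\dots\subsetneq K_k=K ,
\]
where $K_0$ consists of the elements of bounded height. Put $w_0=1$. For
$i\ge1$ choose an element of $K_i\setminus K_{i-1}$, and let $1/w_i$ be its
height rounded up to an integer. Then $K_i$ consists of the elements of $K$
of height $O(1/w_i)$, and $K_{i-1}$ of those of height $o(1/w_i)$.

Let $m_i$ be the transcendence degree of $K_i$. Choose
$\alpha_1,\dots,\alpha_m\in K$ so that the first $m_i$ form a transcendence
basis of $K_i$, for every $i$. By Lemma~\ref{lem:coordinate}, we can shift
them by constants so that $(G\times\Gm^m,(x,\alpha))$ is nonspecial. We
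replace $G$ by this group, keeping $K$, $E$ and $U_n$.

\emph{The system.} Suppose $G/H$ and $G/H'$, with their marked points, are
defined over $K_i$. Then so is $G/(H\cap H')^0$, which is isogenous to a
subgroup of their product. Hence there is a largest quotient $G_i$ with
$\kk(G_i)\subseteq K_i$. It surjects onto $G_{i-1}$ and onto $\Gm^{m_i}$.
Thus $\kk(G_i)=K_i$, and $G_k=G$.

Put $E^{(0)}=E$ and $E^{(i)}=(E\cap\ker(A\to A_{i-1}))^0$. Let $E_i$ and
$\overline E_i$ be the images of $E^{(i)}$ and $E$ in $A_i$, and put
$g'_i=\dim A_i/\overline E_i$. For $i\ge1$, the map
$A_i/E_i\to(A_i/\overline E_i)\times A_{i-1}$ has finite kernel. Also
$\hh(p_{i-1})=O(1/w_{i-1})$. So hypothesis (i) and (N4) give
$w_i\hh(p_i\bmod E_i)\to0$ for all $i\ge0$, and $(G_i,E_i,w_i)$ is a
weighted system.

\emph{The relations.} Put $\fX_i=\fX(G_i)$ and $\fY_0=\fX_0$. Choose
complements $\fX_i=\fX_{i-1}\oplus\fY_i$. Let $V$ be the limit, in the
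Grassmannian, of the $c$-dimensional spaces
\[
 V_n=\Bigl\{(\chi_i)\in\bigoplus\fY_i:\sum w_i\chi_i\in U_n\Bigr\}.
\]
Let $\chi\in V$ be the limit of $\chi^n\in V_n$. Restrict the identity in
hypothesis (ii) to $E^{(i)}$. The terms of index less than $i$ vanish, so
\[
 w_iq_{\chi^n_i}|_{E^{(i)}}=-\sum_{j>i}w_jq_{\chi^n_j}|_{E^{(i)}} .
\]
The right side has N\'eron--Tate height $O(\sum_{j>i}w_j)=o(w_i)$. By (N4),
$w_i\hh(q_{\chi^n_i}|_{E_i})\to0$. Hypothesis (iii) gives
$\|u^w_{\chi^n}(b)\|\to0$. The seminorms $(w_i\hh(q_\psi))^{1/2}$ and
$w_i\|u_\psi(b_i)\|$ on $\fX_i$ are $O(|\psi|)$, so both limits also hold
for $\chi$. Thus $V$ lies in $\fN$ and is null. So is the copy of
$\fX_{i-1}$ in the $i$th summand of $\bigoplus\fX_i$, because
$w_i/w_{i-1}\to0$. We apply Proposition~\ref{prop:bounded} to
\[
 U=V\oplus\bigoplus_{i\ge1}\fX_{i-1}.
\]
With $U'$ as defined there and $c'=c-\dim(U/U')$, it gives
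\begin{equation}\label{eq:count1}
 c-c'\le\kappa(U').
\end{equation}

\emph{Constant characters.} Apply (N2) with $Y=B_0$. It gives a quotient
$G_*$ of $G_0$, defined over $\Qbar$ together with its marked point, such
that $\fX(G_*)=\mathsf C^\perp$. For $\chi\in U'$, the function
$u_{\chi_0}$ therefore depends only on the place. So the projection
$\widetilde U$ of $U'$ to the factors $i\ge1$ consists of convergent
characters.

This projection is injective. To see it, let $(\chi_0,0,\dots,0)\in U'$.
Then $u_{\chi_0}=0$ at every place. The Betti map of $p_0\bmod E_0$ is
generically submersive, while that of the constant point of $A_*$ has rank
zero. Hence $E_0$ maps onto $A_*$. Since $\chi_0\in\fN_0$, the constant
element $q_{\chi_0}\in A_*^\vee(\Qbar)\otimes\R$ has height zero, so it
vanishes. Thus $\chi_0$ is a real combination of independent homomorphisms
$G_*\to\Gm$. Their values at the marked point are multiplicatively
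independent, because $G_*$ is nonspecial. By the $S$-unit theorem, their
vectors of logarithmic absolute values are independent over $\R$. So
$\chi_0=0$.

By Lemma~\ref{lem:compensation}, $\dim\F_0\le m_0-g'_0$. If $k=0$, then
$U'=0$ and \eqref{eq:count1} finishes the proof. Otherwise
Proposition~\ref{prop:leaves}, applied to the factors $i\ge1$, gives
\begin{equation}\label{eq:count2}
 \kappa(U')\le m_0-g'_0+\max_H\delta_{\widetilde U}(H).
\end{equation}

\emph{The unbounded scales.} Apply Proposition~\ref{prop:unbounded} to the
weighted system formed by the factors $i\ge1$. The maximum is attained at
an $H$ with $\kk(G_i/H_i)\subseteq K_{i-1}$. So $G_i/H_i$ is a quotient of
$G_{i-1}$. Put $s_i=\dim\fX_{i-1}-\dim\fX(G_i/H_i)$. We estimate the three
terms of $\delta_{\widetilde U}(H)$.

First, $A_{H_i}$ contains $\ker(A_i\to A_{i-1})$, so
$a_{E_i}(H_i)\ge g'_i-g'_{i-1}$. Second, $\widetilde U$ has dimension
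$c'+\sum\dim\fX_{i-1}$ and contains $\bigoplus\fX(G_i/H_i)$, so
$\rank(\widetilde U|T_H)=c'+\sum s_i$. Third, the image of $H_i$ in
$\Gm^{m_{i-1}}$ has dimension at most $s_i$. The quotient torus is a
quotient of $G_i/H_i$, and its marked point has algebraically independent
coordinates. So $m(G_i/H_i)\ge m_{i-1}-s_i$. Together these give
\[
 \delta_{\widetilde U}(H)\le(m-m_0)-(g'-g'_0)-c' .
\]
With \eqref{eq:count1} and \eqref{eq:count2}, we obtain $c\le m-g'$.
\end{proof}

\subsection{Subgroups over the algebraic numbers}\label{sec:subgroups}
From now on subgroups need not be connected. Let $s\in S(\Qbar)$, and let
$H\subseteq\G_s$ be one of the subgroups defining $\G_\E^{[j]}$. Then
$\G_s/H^0$ has abelian quotient $\A_s/\E_s$, and
\[
 U(H):=\fX(\G_s/H^0)\subseteq\R^r
\]
has dimension at least $j-g'$. Every point of $H$ is torsion in
$\G_s/H^0$. So (N4) gives, for algebraic points $x\in H+z$ and for
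$\chi\in U(H)$,
\begin{equation}\label{eq:subgroup}
 q_\chi(s)|_\E=0,\quad u_\chi(x)=u_\chi(z),\quad
 \hh(p(x)\bmod\E)=\hh(p(z)\bmod\E).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Suppose the set is dense for every $\eps$. There are only countably many
closed subsets defined over $\Qbar$. So there is a generic sequence
$x_n\in H_n+z_n$ in $X$ with the canonical height of $z_n$ tending to zero.
By \eqref{eq:subgroup}, $\hh(p(x_n)\bmod\E)\to0$.

Under assumption (ii), a nonspecial subvariety of $\A/\E$ with a generic
small sequence has Betti rank $2g'$. This is the abelian case of
\cite[Corollaries~7.3 and~7.4]{ND}, deduced there from
\cite{Kuehne,DGH}. So assumption (i) holds in either case, and
$\ell(X)\ge g'$. Apply Theorem~\ref{thm:key} to the tautological section
over the smooth locus of $X$, with $U_n\subseteq U(H_n)$ of dimension
$\ell(X)+1-g'$. It gives $\ell(X)+1\le\ell(X)$, a contradiction.
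\end{proof}

\subsection{Specialization at roots of unity}
Each transcendental coefficient adds one to the dimension of the base. If
we specialize it to a root of unity, it also adds one relation. The complex
case thus follows from the algebraic one.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the set is dense for every $\eps$. Take the quotient in (N3), and
pass to a finite cover of a smooth open subset of its classifying image.
Codimensions of subgroups drop by at most the dimension of the kernel, and
$\T_\eps$ maps into $\T_{C\eps}$. We obtain a nonspecial section $x$ over a
complex base $B$, and an integer $j>\dim B$, such that
\[
 \Sigma_\eps=\{b\in B(\C):x(b)\in\G_\E^{[j]}+\T_\eps\}
\]
is dense for every $\eps$. The section $p(x)\bmod\E$ generates $\A/\E$ and
has a dense set of torsion values. By \cite[Theorem~1.3]{GH}, its Betti
rank is $2g'$. In particular $j>g'$.

Spread the data out over a dominant morphism $\mathcal B\to S_0$ of smooth
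irreducible $\Qbar$-varieties, with $B$ the fibre over a generic complex
point. Put $e=\dim S_0$. The generic Mumford--Tate group over $\mathcal B$
contains the one over $B$. So the family over $\mathcal B$ is nonspecial.
Its Betti rank modulo $\E$ is still $2g'$. By Lemma~\ref{lem:coordinate},
there is a transcendence basis $\alpha=(\alpha_1,\dots,\alpha_e)$ of
$\Qbar(S_0)$ such that $(\G\times\Gm^e,(x,\alpha))$ is nonspecial.

Let $b\in\Sigma_\eps$, say $x(b)\in H+z$ with $z\in\T_\eps$. Let
$Y\subseteq\mathcal B$ be the closure of $b$ over $\Qbar$. The subgroup $H$
spreads out over a finite cover of a dense open subset of $Y$. So a
relation of the same kind, with the same $z$, holds on a dense open subset
of $Y$. Since $Y$ dominates $S_0$, its algebraic points at which all
$\alpha_i$ are roots of unity are dense. The union of these $Y$ is dense in
$\mathcal B$.

Letting $\eps\to0$, we obtain a generic sequence in $\mathcal B(\Qbar)$. By
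\eqref{eq:subgroup}, it satisfies the hypotheses of Theorem~\ref{thm:key}
for $\G\times\Gm^e$, with $c=j-g'+e$. Hence
$j+e\le\dim\mathcal B=\dim B+e$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Clearly (iii) implies (i). Theorem~\ref{thm:main} and
\cite[Theorem~1.3]{GH} show that (i) implies (ii). Assume (ii), and choose
a point where the abelian and mixed ranks are both maximal. On the abelian
Betti fibre through it, the holomorphic map $\mathsf t-\mathsf wa_2$ has
rank $\ell(X)-g$. Choose that many of its coordinates with independent
differentials. The pushout of $\G$ by these coordinates has relative
dimension $\ell(X)$, and $X$ has full mixed rank in it. By
\cite[Proposition~2.10]{ND}, full mixed rank implies that torsion values
are Zariski dense. The corresponding points of $X$ lie in
$\G_0^{[\ell(X)]}\subseteq\G_0^{[j]}$.
\end{proof}

\section{Heights of monomials and Pell equations}\label{sec:pell}
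Theorem~\ref{thm:key} limits the number of directions in which the seminorm
$\chi\mapsto\|u_\chi(x)\|$ is small. Linear algebra turns this into a
statement about coordinates.

\begin{proof}[Proof of Corollary~\ref{cor:monomials}]
We may assume that the points with torsion abelian projection are dense.
Then the abelian Betti rank is $2g$ by \cite[Theorem~1.3]{GH}. Put
$k=d-\ell(X)\le r$. Apply Theorem~\ref{thm:key} with $\E=0$. It gives
$\eps_0>0$ and a dense open $X^\circ$ such that, for the points $x$ in
question, no subspace of dimension $r-k+1$ satisfies
$\|u_\chi(x)\|\le\eps_0|\chi|$ throughout.

By John's theorem, there is a semipositive symmetric matrix $M$ with
\[
 \chi^{\mathsf t}M\chi\le\|u_\chi(x)\|^2\le r\,\chi^{\mathsf t}M\chi .
\]
At least $k$ of its eigenvalues are at least $\eps_0^2/r$. So
$M\ge(\eps_0^2/r)\Pi$ for an orthogonal projector $\Pi$ of rank $k$. The
principal $k\times k$ minors of $\Pi$ sum to $1$, so one of them, with
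index set $J$, is at least $2^{-r}$. The eigenvalues of that submatrix are
at most $1$, so each is at least $2^{-r}$. Hence
$\|u_a(x)\|\ge\eps_0(r2^r)^{-1/2}|a|$ for $a\in\Z^J$. Finally, additivity
and the product formula give $2h(\prod_jt_j^{a_j})=N\|u_a(x)\|$.
\end{proof}

We apply this to the nodal curves of \cite[\S8.1]{ND}. Over a smooth
irreducible $S/\Qbar$, let $D_s$ be a family of monic squarefree
polynomials of degree $2g+2$. On the curve $y^2=D_s(x)$ choose $r$ disjoint
pairs $a_j^\pm$ of distinct finite points exchanged by the hyperelliptic
involution. Identifying each pair gives a nodal curve. Its generalized
Jacobian is an extension of the Jacobian by $\Gm^r$, marked by the class
$[\infty_--\infty_+]$.

The Pell equation for $D_s$ is solvable exactly when this class has finite
order $N$ in the ordinary Jacobian. In that case let $\varphi_s$ have
divisor $N(\infty_--\infty_+)$, and put
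$\lambda_j(s)=\varphi_s(a_j^+)/\varphi_s(a_j^-)$.

\begin{corollary}
Suppose the marked section is relatively nonspecial and
$g\le\dim S<g+r$. There are $\eps>0$ and a dense open $S^\circ\subseteq S$
with the following property. For each $s\in S^\circ(\Qbar)$ at which the
Pell equation is solvable, there is a set $J$ of $g+r-\dim S$ nodes such
that
\[
 h\Bigl(\prod_{j\in J}\lambda_j(s)^{n_j}\Bigr)\ge\eps N\max_j|n_j|
 \qquad\text{for all }(n_j)\in\Z^J.
\]
\end{corollary}
\begin{proof}
Up to inversion, the $\lambda_j(s)$ are the toric coordinates of $N$ times
the marked point. Apply Corollary~\ref{cor:monomials} to the image of the
section, for which $\ell\le\dim S$.
\end{proof}

\end{document}
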